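\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\RR}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ccP}{\mathscr P}
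\newcommand{\dive}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\les}{\lesssim}

\title[Free-boundary MHD]{Well-posedness and ill-posedness for the 3D compressible
free-boundary MHD equations in the case of a gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when the ideal compressible MHD equations in three space dimensions
are locally well posed, with a finite loss of derivatives, for a gas with a physical
vacuum boundary. For an isentropic gas this happens if and only if the ratio of the
magnetic pressure to the gas pressure vanishes on the boundary. For a stably
stratified gas the ratio has to stay below an explicit threshold, given by Newcomb's
criterion for magnetic buoyancy. Above the threshold, generic data of finite
smoothness have no solution of comparable smoothness on any time interval.
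The proof combines the energy principle with a form of the compressible Cauchy
invariance that survives the Lorentz force.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we give a necessary and sufficient condition for the local
well-posedness of the free-boundary equations of ideal compressible
magnetohydrodynamics (MHD) in the case of a gas (Theorems~\ref{T1} and~\ref{T2} and
Corollary~\ref{C1} below). The density vanishes on the moving boundary, a situation
excluded from the theory in \cite{LZ,ST,TW}. We assume no symmetry and no smallness.

The equations, posed in a moving domain $\Om(t)\subset\RR^3$, read
\begin{subequations}\label{mhd}
\begin{alignat}{2}
\pa_t\rho+\dive(\rho u)&=0 &\quad&\text{in }\Om(t),\\
\rho(\pa_tu+u\cdot\nabla u)+\nabla q&=B\cdot\nabla B &&\text{in }\Om(t),\\
\pa_tp+u\cdot\nabla p+\ga p\dive u&=0 &&\text{in }\Om(t),\\
\pa_tB=\curl(u\times B),\quad \dive B&=0 &&\text{in }\Om(t),\\
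\rho=0,\quad p=0,\quad B&=0 &&\text{on }\pa\Om(t),
\end{alignat}
\end{subequations}
and $\pa\Om(t)$ is carried by the flow of $u$. Here $\rho$, $u$, $p$, and $B$ are the
density, velocity, gas pressure, and magnetic field, $\ga>1$ is the adiabatic exponent, and
\[
q=p+\tfrac12|B|^2
\]
is the total pressure. There is no field outside the gas. The boundary is a
\emph{physical vacuum} when the squared sound speed $\ga p/\rho$ is comparable to the
distance to $\pa\Om(t)$.

Fix a bounded domain $\Om\subset\RR^3$ with smooth boundary $\Ga$, and a function
$d\in C^\infty(\overline\Om)$ which is positive in $\Om$ and equals the distance to
$\Ga$ near $\Ga$. Let $\eta(t,\cdot)\colon\Om\to\Om(t)$ be the flow map, so that
$\pa_t\eta=u\circ\eta$, and let $J=\det\nabla\eta$.

\begin{notation}
From now on $\rho,p,q,B$ stand for their compositions with $\eta$. The symbols
$\pa_k$, $\nabla$, $\dive$ refer to the variable $y\in\Om$, and
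$D_i=((\nabla\eta)^{-1})^k_i\pa_k$ are the Eulerian derivatives. We sum over repeated
indices. By the Piola identity, $D_i$ is formally skew-adjoint for the measure $J\,dy$.
\end{notation}

The equations for $\rho$, $p$, and $B$ integrate to
\begin{equation}\label{frozen}
\rho=\rho_*J^{-1},\qquad p=p_*J^{-\ga},\qquad B=J^{-1}B_*\cdot\nabla\eta,
\end{equation}
where $\rho_*,p_*,B_*$ depend only on $y$. They are the initial values of $\rho,p,B$
when $\eta(0,\cdot)$ is the identity.

\begin{assumption}\label{A1}
Throughout the paper,
\begin{equation}\label{ref}
\rho_*=d^\al\bar\rho,\qquad p_*=d^{\al+1}\bar p,\qquad
B_*=d^{(\al+\kappa)/2}\,b,\qquad \dive B_*=0,
\end{equation}
where $\bar\rho,\bar p,b\in C^\infty(\overline\Om)$, the functions $\bar\rho,\bar p$
are positive on $\overline\Om$, $\kappa\ge1$ is an integer, and $\al$ is a real number
with $\al(\ga-1)\ge1$.
\end{assumption}

Thus the boundary is a physical vacuum, and the squared sound and Alfv\'en speeds are
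smooth up to $\Ga$. The isentropic gas, $p=\rho^\ga$, has $\al(\ga-1)=1$. If
$\al(\ga-1)>1$, the entropy increases toward the boundary, so that the stratification is
stable in the absence of a field. An exponent $\kappa<1$ would make the acceleration
unbounded at boundary points where $b\neq0$. Fields as in \eqref{ref} are obtained by taking
the curl of $d^{1+(\al+\kappa)/2}$ times any smooth vector field. If $\al$ is an integer,
every smooth divergence-free field with $|B_*|^2\le Cp_*$ has the form \eqref{ref}.
Note that $\dive B_*=0$ gives $(\al+\kappa)\,b\cdot\nabla d=-2d\dive b$, so $b$ is tangent
to $\Ga$.

With \eqref{frozen}, the system \eqref{mhd} reduces to the Cauchy problem
\begin{subequations}\label{lag}
\begin{gather}
\Phi(\eta):=\pa_t^2\eta+\rho^{-1}(Dq-B\cdot DB)=0
\quad\text{in }[0,T]\times\overline\Om,\label{lag1}\\
\eta(0,\cdot)=\eta_0,\qquad \pa_t\eta(0,\cdot)=\eta_1 .
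\end{gather}
\end{subequations}
We have
\begin{equation}\label{qbar}
q=d^{\al+1}\bar q,\qquad
\bar q=\bar pJ^{-\ga}+\tfrac12d^{\kappa-1}J^{-2}|b\cdot\nabla\eta|^2,
\end{equation}
and so $\Phi(\eta)-\pa_t^2\eta$ is a smooth function of $y\in\overline\Om$, $\nabla\eta$,
and $\nabla^2\eta$. No boundary condition is imposed. A \emph{datum} is a pair
$(\eta_0,\eta_1)$ in which $\eta_0$ is an orientation-preserving embedding of
$\overline\Om$. A \emph{solution} is a $C^2$ map with $J>0$ satisfying \eqref{lag}. It
remains an embedding for a short time, during which it yields a solution of \eqref{mhd}.

The quantity that decides well-posedness is
\begin{equation}\label{newcomb}
\cN[\eta]=\al-\frac{(\al+1)q}{\ga p}
=\al-\frac{\al+1}{\ga}\Bigl(1+\frac{|B|^2}{2p}\Bigr).
\end{equation}
By \eqref{qbar}, it is a smooth function of $y\in\overline\Om$ and $\nabla\eta$.

\begin{notation}
The letter $Z$ denotes any of the vector fields $\pa_t$, $d\,\pa_k$, and
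$\pa_kd\,\pa_l-\pa_ld\,\pa_k$. The spatial ones span the smooth fields tangent to $\Ga$.
We write $Z^I$ for a product of $|I|$ of them, and set
\[
|u|_N=\max_{|I|\le N}\norm{Z^Iu}_{L^\infty},\qquad
\norm{u}_N=\max_{|I|+5j\le N}\norm{Z^I\nabla^ju}_{L^\infty},
\]
with norms taken over $[0,T]\times\Om$. Thus $\norm u_N\le C_N\norm u_{C^N}$, and $u$ is
smooth up to the boundary when all $\norm u_N$ are finite. The weight $5$ is chosen for
convenience. We put $H=L^2(\Om,\rho_*dy)$, with inner product $(\cdot,\cdot)_H$.
\end{notation}

Our main results are the following.

\begin{theorem}\label{T1}
Let $(\eta_0,\eta_1)$ be a smooth datum, and assume one of the conditions
\begin{itemize}
\item[(a)] $\cN[\eta_0]>0$ on $\Ga$;
\item[(b)] $\al(\ga-1)=1$, and $|B_*|^2/p_*=0$ on $\Ga$.
\end{itemize}
Then there are $T>0$ and an integer $r$ with these properties.
\begin{itemize}
\item[(i)] The problem \eqref{lag} has a unique solution in
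$C^\infty([0,T]\times\overline\Om)$.
\item[(ii)] The same holds for all data in a $C^\infty$ neighborhood of $(\eta_0,\eta_1)$,
and the solution depends continuously on the datum in $C^\infty$.
\item[(iii)] For each integer $K\ge2r$, every datum in some $C^K\times C^K$ neighborhood of
$(\eta_0,\eta_1)$ has a solution on $[0,T]$ with $\norm\eta_{K-r}<\infty$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{T2}
There is $K_0=K_0(\al)$ such that the following holds for all integers $K\ge K_0$ and
$k\ge3K/4$. Let $\cU_K$ be the open set of data in
$C^K(\overline\Om)\times C^K(\overline\Om)$ with $\min_\Ga\cN[\eta_0]<0$. The data for which
\eqref{lag} has a solution with $\norm\eta_k<\infty$, for some $T>0$, form a meager subset
of $\cU_K$.
\end{theorem}

We say that \eqref{lag} is \emph{well posed with finite loss} at a smooth datum if
(i)--(iii) hold for some $T$ and $r$.

\begin{corollary}\label{C1}
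The problem \eqref{lag} is well posed with finite loss at a smooth datum if and only if
{\rm(a)} or {\rm(b)} holds. For an isentropic gas, it is so if and only if $|B_*|^2/p_*$
vanishes on $\Ga$.
\end{corollary}

For example, take $p=\rho^2$, a smooth density vanishing simply on $\Ga$, and any smooth
divergence-free field vanishing on $\Ga$. The problem is then well posed with finite loss
exactly when $\nabla B_*$ also vanishes on $\Ga$. The usual sign condition,
$\rho^{-1}Dq\cdot Dd>0$ on $\Ga$, holds for all our data, including those of
Theorem~\ref{T2}. The obstruction is a different one: magnetic buoyancy acts at distance
$d$ from the boundary with a growth rate of order $d^{-1/2}$. We stress that
Theorem~\ref{T2} concerns data of finite smoothness. It does not assert nonexistence for
$C^\infty$ data. Also, we make no attempt to minimize $r$.

We turn to earlier work, beginning with incompressible fluids. Under the Taylor sign
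condition, a priori estimates for the free-boundary MHD equations are due to Hao and Luo
\cite{HL1}, and solutions were constructed by Gu and Wang \cite{GW}. Low regularity
well-posedness was obtained in \cite{IPTT} and \cite{HY}, and ill-posedness without the sign
condition in \cite{HL2}.

For compressible MHD, Secchi and Trakhinin \cite{ST} solved the plasma-vacuum problem under
a non-collinearity condition. Trakhinin and Wang \cite{TW} treated the problem without an
exterior field under the sign condition, and Lindblad and Zhang \cite{LZ} proved estimates
for it with no loss of derivatives. These works require the density to be bounded from
below. See also \cite{STW} for relativistic plasma-vacuum interfaces.

For a gas without a magnetic field, the physical vacuum problem was solved by Coutand and
Shkoller \cite{CS} and by Jang and Masmoudi \cite{JM}, and at low regularity by Ifrim and
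Tataru \cite{IT}. Self-gravitating and relativistic gases are treated in \cite{GL} and
\cite{DIT}. To our knowledge, neither well-posedness nor ill-posedness was known for
\eqref{mhd} in several dimensions when the support of the field reaches a physical vacuum
boundary.

Several ingredients of the proof are borrowed. Our starting point is the method of Disconzi
and Kukavica \cite{DK}, who recover derivatives of the flow map of a compressible liquid
from the identity $\rho J=\rho_*$ and a compressible Cauchy invariance. The quadratic form
in Lemma~\ref{Llin} is that of the energy principle \cite{BFKK,FR}. The inequality $\cN>0$
is the boundary limit of Newcomb's stability criterion for a plane-parallel equilibrium
\cite{N}, whose failure gives Parker's instability \cite{P}. The displacements in
Lemma~\ref{Lneg} are of the type used by Newcomb, and the convexity argument in
Proposition~\ref{Pgrowth} adapts one given for static equilibria in \cite{LMP}. Norms in
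which normal derivatives carry extra weight go back to \cite{Ch,YM}. The Nash--Moser theorem
was applied to liquids in \cite{L,TW} and to spherically symmetric gaseous stars in \cite{M}.

\subsection{Strategy and organization of the paper}
The Lorentz force destroys the Cauchy invariance of the vorticity, and the error has as many
derivatives as the main term. However, near $\Ga$ the error involves only $Z$ derivatives of
$\eta$ and $J$ (Proposition~\ref{Pcauchy}). The identity therefore still produces a normal
derivative of the flow map, at the price of a fixed number of $Z$ derivatives. For the
linearized equation we can afford this price, provided that the $Z$ derivatives are
estimated without any information on the curl.

Section~\ref{sec2} contains the function spaces, the linearized equation, and the Cauchy
invariance. In Section~\ref{sec3} we estimate the $Z$ derivatives of solutions of the
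linearized equation. This is the only estimate that uses (a) or (b). Normal
derivatives are recovered in Section~\ref{sec4}. In Section~\ref{sec5} we show that nearby
solutions separate rapidly when $\cN$ takes a negative value on $\Ga$. The theorems and the
corollary are proved in Section~\ref{sec6}.

\section{Auxiliary results}\label{sec2}

We collect here the facts on which both theorems rest.

\begin{notation}
We write $X\les Y$ for $X\le CY$. A function is \emph{flat} if all its derivatives vanish
at $t=0$. The space $C^\infty([0,T]\times\overline\Om)$, graded by the norms
$\norm\cdot_N$, is denoted by $\cF$, and its subspace of flat functions by $\cF_0$.

On a collar $\{0\le d\le d_0\}$ we use coordinates $(y^1,y^2,y^3)$, where $y^1,y^2$ are local
coordinates on $\Ga$ and $y^3=d$. The indices $a,a'$ take the values $1,2$. There, the
fields $Z$ may be replaced by $\pa_t,\pa_1,\pa_2,y^3\pa_3$.

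A \emph{coefficient} is a smooth function of $y\in\overline\Om$ and of finitely many
derivatives of $\eta$, defined where $J>0$. The symbol $\cZ^j\xi$ denotes a linear
combination, with such coefficients, of the components of $Z^I\xi$ with $|I|\le j$.
\end{notation}

We recall the terminology of \cite{H}. A map $P$ between graded Fr\'echet spaces is
\emph{tame} if it is continuous and if near each point
$\norm{P(u)}_N\le C_N(1+\norm u_{N+r})$ for some $r$ and all $N$. It is \emph{smooth tame}
if it is smooth and all its derivatives are tame. A space is \emph{tame} if it is a direct
summand, through tame linear maps, of the space of exponentially decreasing sequences in a
Banach space.

\begin{theorem}[{\cite[Theorems II.3.1.1 and III.1.1.1]{H}}]\label{TNM}
Let $P$ be a smooth tame map from an open subset $U$ of a tame space to a tame space.
Suppose that $P'(u)$ is bijective for all $u\in U$ and that $(u,f)\mapsto P'(u)^{-1}f$ is
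tame. Then $P$ is locally invertible, and its local inverses are smooth tame.
\end{theorem}

\begin{lemma}\label{Ltame}
The spaces $\cF$ and $\cF_0$ are tame. If $N$ is a positive multiple of $5$, then
\begin{gather}
\norm u_n\les\norm u_0^{1-n/N}\norm u_N^{n/N},\qquad 0\le n\le N,\label{interp}\\
\norm{uv}_N\les\norm u_N\norm v_0+\norm u_0\norm v_N,\qquad
\norm{\Psi(u)}_N\les1+\norm u_N,\label{moser}
\end{gather}
where $\Psi$ is smooth and $u$ takes values in a fixed compact subset of its domain in the
last inequality. The same inequalities hold on the collar, and for the norms $|\cdot|_N$
with any $N\geq1$.
\end{lemma}

\begin{proof}
Seeley's extension operator \cite{S} is a rapidly convergent sum of reflected dilations, so
it is bounded in each of our norms. Together with a partition of unity, it reduces the
statements to functions on $\RR^4$, with $Z=(\pa_t,\pa_1,\pa_2,y^3\pa_3)$ and with $\pa_3$ in
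place of $\nabla$. In the case of $\cF_0$ we extend by zero to $t<0$, and we return to flat
functions by subtracting the Seeley extension of $u|_{t\le0}$.

The four fields $Z$ generate an action of $\RR^4$ on $L^\infty$ by isometries. Let $\Pi_l$,
$l\ge0$, be the Littlewood--Paley operators of this action, and let $\Delta_k$, $k\ge0$, be
those of the translations in $y^3$. With the usual enlarged operators,
\[
u=\sum_{k,l}\widetilde\Delta_k\widetilde\Pi_l\,\Pi_l\Delta_ku .
\]
The commutator of $y^3\pa_3$ with $\Delta_k$ or $\widetilde\Delta_k$ is a Fourier multiplier
of the same kind. Hence, with $\Lambda_{kl}=\max(2^{k/5},2^l)$,
\[
\norm{\Pi_l\Delta_ku}_{L^\infty}\les\Lambda_{kl}^{-N}\norm u_N,\qquad
\norm{Z^I\pa_3^j\widetilde\Delta_k\widetilde\Pi_lv}_{L^\infty}
\les2^{kj+l|I|}\norm v_{L^\infty}.
\]
There are $O(i+1)$ pairs $(k,l)$ with $2^i\le\Lambda_{kl}<2^{i+1}$. Grouping them exhibits
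our space as a tame direct summand of the exponentially decreasing sequences in
$\ell^\infty(L^\infty)$.

If $j,|I|>0$, the sum of $2^{kj+l|I|}$ over such a group is $O(2^{i(|I|+5j)})$. For
$|I|+5j<N$, we multiply this by $\min(\norm u_0,2^{-iN}\norm u_N)$ and sum in $i$, which
gives the bound for $Z^I\pa_3^ju$ required in \eqref{interp}. If $j=0$ or $|I|=0$, we argue
in the same way with only one of the two decompositions. Finally, \eqref{moser} follows from
\eqref{interp} and the Leibniz and chain rules.
\end{proof}

In particular, $\Phi$ is a smooth tame map on the open subset of $\cF$ where $J>0$. We
denote its derivative at $\eta$ by $L$ or $L_\eta$. For a vector field $\xi$, set
\begin{equation}\label{var}
\theta=D_i\xi^i,\qquad \delta B=B\cdot D\xi-\theta B,\qquad
\delta q=-\ga p\,\theta+B\cdot\delta B .
\end{equation}
In the next lemma $\eta$ need not be a solution.

\begin{lemma}\label{Llin}
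We have
\begin{equation}\label{lin}
\rho(L\xi)_i=\rho\,\pa_t^2\xi_i+D_i\delta q+\theta D_iq-D_i\xi^jD_jq-B\cdot D\,\delta B_i
\end{equation}
and, with only spatial fields $Z$ on the right,
\begin{equation}\label{null}
\theta D_iq-D_i\xi^jD_jq=d^\al\cZ^1\xi .
\end{equation}
For $\xi,\xi'$ smooth on $\overline\Om$, the form $Q(\xi,\xi')=(L\xi-\pa_t^2\xi,\xi')_H$ is
symmetric. The quadratic form $Q(\xi)=Q(\xi,\xi)$ equals $Q_+(\xi)+Q_1(\xi)$, where
\begin{align}
Q_+(\xi)&=\int_\Om\bigl(\ga p\,\theta^2+|\delta B|^2\bigr)J\,dy,\label{Qplus}\\
Q_1(\xi)&=\int_\Om\xi^i(\theta D_iq-D_i\xi^jD_jq)J\,dy
=\int_\Om q\,(D_i\xi^jD_j\xi^i-\theta^2)J\,dy.\label{Qone}
\end{align}
Moreover, for certain coefficients $c_{ij}$,
\begin{equation}\label{square}
\begin{split}
Q(\xi)=\int_\Om\Bigl(&\ga p\Bigl(\theta+\frac{\xi\cdot Dq}{\ga p}\Bigr)^2+|\delta B|^2\\
&+(\al+1)\bar q\,\cN d^{\al-1}(\xi\cdot Dd)^2+d^\al c_{ij}\xi^i\xi^j\Bigr)J\,dy .
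\end{split}
\end{equation}
\end{lemma}

\begin{proof}
The variations of $J$, $D_i$, $B$, and $q$ in the direction $\xi$ are $J\theta$,
$-D_i\xi^jD_j$, $\delta B$, and $\delta q$. The operator
$\rho^{-1}B\cdot D=\rho_*^{-1}B_*\cdot\nabla$ does not vary. This gives \eqref{lin}.
By \eqref{qbar}, the left side of \eqref{null} is the sum of
\[
(\al+1)d^\al\bar q\,(D_id\,D_j-D_jd\,D_i)\xi^j
\]
and of terms $d^{\al+1}\pa_k\xi^j$ multiplied by coefficients. This proves \eqref{null}.

We multiply \eqref{lin} by $J\xi'^i$ and integrate by parts. No boundary terms appear, since
$q$, $Dq$, and $B$ vanish on $\Ga$. The terms containing $\delta q$ and $\delta B$ give
$\ga p\theta\theta'+\delta B\cdot\delta B'$. The terms containing $Dq$ give
$q(D_i\xi^jD_j\xi'^i-\theta\theta')$ when the derivative is moved off $q$. This proves the
symmetry and \eqref{Qplus}--\eqref{Qone}. Moving instead $D_i$ off $\xi^j$, we get
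\[
Q_1(\xi)=\int_\Om\bigl(2\theta\,\xi\cdot Dq+\xi^i\xi^jD_iD_jq\bigr)J\,dy .
\]
We complete the square in $\theta$ and obtain \eqref{square}, because
\[
D_iD_jq-\frac{D_iq\,D_jq}{\ga p}=(\al+1)\bar q\,\cN d^{\al-1}D_id\,D_jd+d^\al c_{ij}.
\qedhere
\]
\end{proof}

The last result of this section is the version of the Cauchy invariance that we need. Let
\[
\omega_{kl}=\pa_k\pa_t\eta\cdot\pa_l\eta-\pa_l\pa_t\eta\cdot\pa_k\eta .
\]
For solutions of the barotropic Euler equations, $\omega$ does not depend on time \cite{DK}.

\begin{proposition}\label{Pcauchy}
In collar coordinates, every smooth $\eta$ with $J>0$ satisfies
\begin{equation}\label{cauchy}
\pa_t\omega_{3a}=\pa_3\Phi(\eta)\cdot\pa_a\eta-\pa_a\Phi(\eta)\cdot\pa_3\eta+\mathcal C_a,
\qquad a=1,2,
\end{equation}
where $\mathcal C_a$ is a smooth function of $y$, of $Z^IJ$ with $|I|\le2$, and of
$Z^I\eta$ with $|I|\le3$.
\end{proposition}

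\begin{proof}
We have $\pa_t\omega_{3a}=\pa_3(\pa_t^2\eta\cdot\pa_a\eta)-\pa_a(\pa_t^2\eta\cdot\pa_3\eta)$.
Hence \eqref{cauchy} holds with $\mathcal C_a=\pa_aF_3-\pa_3F_a$, where
$F_k=(\Phi(\eta)-\pa_t^2\eta)\cdot\pa_k\eta$. By \eqref{frozen} and \eqref{qbar},
\[
F_k=\frac J{\bar\rho}\bigl((\al+1)\bar q\,\pa_kd+d\,\pa_k\bar q\bigr)
-\frac{d^\kappa}{\bar\rho}\,\pa_k\eta\cdot
(b\cdot\nabla-\dive b)\bigl(J^{-1}b\cdot\nabla\eta\bigr).
\]
Since $b$ is tangent to $\Ga$, the function $\bar q$ depends only on $y$, $J$, and $Z\eta$.
Every $\pa_3$ that falls on $\bar q$ or $\eta$ above comes with a factor $d$, and
$\pa_ad=0$. Therefore $F_3$ and $F_a/d$ are smooth functions of $y$, of $Z^IJ$ with
$|I|\le1$, and of $Z^I\eta$ with $|I|\le2$. It remains to write
$\pa_3F_a=(1+d\,\pa_3)(F_a/d)$.
\end{proof}

\section{Energy estimates}\label{sec3}

In this section we solve $L\xi=f$ and bound the $Z$ derivatives of $\xi$. We call
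$\eta^\circ\in\cF$ \emph{admissible} if, for all $t\in[0,T]$, the map $\eta^\circ(t)$ is an
orientation-preserving embedding satisfying (a) or (b). This is an open condition. In case
(b) we may assume that $\kappa\ge2$. Indeed, if $\kappa=1$, then $b/d$ is smooth, and we can
take $\kappa=3$ instead.

\begin{assumption}\label{A2}
In Sections~\ref{sec3} and~\ref{sec4}, the map $\eta^\circ$ is admissible, $\eta\in\cF$, the
norm $\norm{\eta-\eta^\circ}_r$ is small, and $f\in\cF_0$. The integer $r$ does not depend
on $N$ and may be increased finitely many times.
\end{assumption}

\begin{notation}
We abbreviate
\[
\ccP_N=C_N\bigl(\norm f_{N+r}+(1+\norm\eta_{N+r})\norm f_r\bigr),
\]
with $C_N$ independent of $\eta$ and $f$. In this section only, coefficients may also depend
smoothly on $d^{1/2}$, and $O(\cdot)$ is a linear expression with such coefficients. Since
$Zd/d$ is smooth, the norm $|\cdot|_N$ of a coefficient is at most $C_N(1+\norm\eta_{N+r})$.
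\end{notation}

\begin{proposition}\label{Penergy}
The equation $L\xi=f$ has a flat solution $\xi\in C^\infty([0,T]\times\Om)$ such that
\begin{equation}\label{weighted}
|d^{(\al+1)/2}\xi|_N\le\ccP_N\ \text{ for all }N,\qquad
\delta q\to0\ \text{ as }d\to0 .
\end{equation}
If $f$ vanishes for $t\le t_0$, then so does every solution that belongs to $\cF_0$.
\end{proposition}

The proof occupies the rest of the section.

\subsection{Reduction to a symmetric system}
We write $\xi=\nabla\eta\,\zeta=\zeta^k\pa_k\eta$. Then $\xi\cdot D=\zeta\cdot\nabla$ and
\begin{equation}\label{pull}
\begin{split}
\theta&=\dive\zeta+\zeta\cdot\nabla\log J,\\
J\,\delta B&=\nabla\eta\,(B_*\cdot\nabla\zeta-\theta B_*)+\zeta^kB_*\cdot\nabla\pa_k\eta .
\end{split}
\end{equation}
Introduce the following operators, which depend neither on $t$ nor on $\eta$:
\[
\cD_1\zeta=d^{1/2-\al}\dive(d^\al\zeta),\qquad
\cD_2\zeta=d^{\kappa/2}\,b\cdot\nabla\zeta,\qquad
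\cD_3\zeta=d^{-1/2}\zeta\cdot\nabla d .
\]
From \eqref{pull} we get
\begin{equation}\label{triang}
\begin{split}
d^{1/2}\theta&=\cD_1\zeta-\al\cD_3\zeta+O(\zeta),\\
d^{1/2}\Bigl(\theta+\frac{\xi\cdot Dq}{\ga p}\Bigr)&=\cD_1\zeta-\cN\cD_3\zeta+O(\zeta),\\
d^{-\al/2}J\,\delta B&=\nabla\eta\,\bigl(\cD_2\zeta
-d^{(\kappa-1)/2}(\cD_1\zeta-\al\cD_3\zeta)\,b\bigr)+O(\zeta).
\end{split}
\end{equation}
Let $\cD=(\cD_1,\cD_2,\cD_3)$ in case (a), and $\cD=(\cD_1,\cD_2)$ in case (b). We claim that
\begin{equation}\label{coer}
Q(\xi)=(A\cD\zeta,\cD\zeta)_H+2(A'\zeta,\cD\zeta)_H+(A''\zeta,\zeta)_H,
\end{equation}
where $A,A',A''$ are matrices of coefficients, and $A$ is symmetric and uniformly positive
definite.

In case (a), choose $C$ so that $\cN+Cd>0$ on $[0,T]\times\overline\Om$. Replacing $\cN$ by
$\cN+Cd$ in the third term of \eqref{square} only changes $c_{ij}$. By \eqref{triang}, the
third, first, and second terms of \eqref{square} then control $\cD_3\zeta$, $\cD_1\zeta$, and
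$\cD_2\zeta$ in turn. In case (b), $\cN/d$ is a coefficient and $\kappa\ge2$. Hence
$\cN\cD_3\zeta$ and $d^{(\kappa-1)/2}\cD_3\zeta$ are $O(\zeta)$, and the third term of
\eqref{square} can be included in the fourth. The claim follows in both cases.

With $G=\nabla\eta^T\nabla\eta$ and $F=\nabla\eta^Tf$, the equation $L\xi=f$ takes the form
\begin{equation}\label{weak}
\bigl(G\pa_t^2\zeta+O(\zeta,\pa_t\zeta),\phi\bigr)_H
+Q(\nabla\eta\,\zeta,\nabla\eta\,\phi)=(F,\phi)_H,
\qquad\phi\in C^\infty(\overline\Om).
\end{equation}
We regard $\cD$ as the closure in $H$ of its restriction to $C^\infty(\overline\Om)$, and we
denote adjoints in $H$ by a star. Set $z=\pa_t\zeta$, $\sigma=A\cD\zeta+A'\zeta$, and
$W=(\zeta,z,\sigma)$. Then \eqref{weak} becomes
\begin{equation}\label{sym}
\mathbb A\,\pa_tW+\mathbb DW=O(W)+(0,F,0),
\end{equation}
where
\[
\mathbb A=\operatorname{diag}(I,G,A^{-1}),\qquad \mathbb DW=(0,\cD^*\sigma,-\cD z).
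\]
The matrix $\mathbb A$ is positive definite, and $(\mathbb DW,W)_H=0$ on the domain of
$\mathbb D$. Gronwall's inequality thus proves the last assertion of
Proposition~\ref{Penergy}.

\subsection{Commutation with tangent fields}
For $0<\ep\le1$ we append to $\cD$ the components $\ep Z\zeta$, with $Z$ ranging over the
spatial fields, and call the result $\cD^\ep$. We extend $A$ by an identity block and $A'$ by
zero. This adds $\ep^2\sum_Z\norm{Z\zeta}_H^2$ to $Q$ and preserves the form of \eqref{sym}.
Let $V$ be the closure of $C^\infty(\overline\Om)$ in the graph norm of $\cD^\ep$.

For a spatial $Z$, let $\cL_Z\zeta=[Z,\zeta]$ be the Lie derivative. With
$\dive_\al\zeta=d^{-\al}\dive(d^\al\zeta)$, we have
\begin{align*}
\dive_\al\cL_Z\zeta&=Z\dive_\al\zeta-\zeta\cdot\nabla\dive_\al Z,\\
\cL_Z\zeta\cdot\nabla d&=Z(\zeta\cdot\nabla d)-\zeta\cdot\nabla(Zd),
\end{align*}
and both $\dive_\al Z$ and $Zd/d$ are smooth. The remaining components of $\cD^\ep$ are
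derivatives along fields tangent to $\Ga$. Consequently,
\begin{equation}\label{comm}
\cD^\ep\cL_Z=(Z+M_Z)\cD^\ep+P_Z .
\end{equation}
Here $M_Z$ is a smooth matrix, and $P_Z$ is a first order operator in the spatial fields $Z$
whose coefficients are smooth in $(y,d^{1/2},\ep)$.

The same computation applies to the pull-back $\varphi^*\zeta$ by a diffeomorphism $\varphi$
of $\overline\Om$, because $(d\circ\varphi)/d$ is smooth and positive. Since $\cD^\ep\zeta$
contains every $\ep Z\zeta$, it gives
\begin{equation}\label{conj}
\cD^\ep(\varphi^*\zeta)=M_\varphi\bigl((\zeta,\cD^\ep\zeta)\circ\varphi\bigr).
\end{equation}
For fixed $\ep$, the matrix $M_\varphi$ is smooth in $y$, in $d^{1/2}$, and in any parameter
on which $\varphi$ depends smoothly. In particular, $\varphi^*$ preserves $V$.

\subsection{The regularized problem}
Fix $\ep>0$. By \eqref{coer}, the regularized form is symmetric, smooth in $t$, and coercive
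on $V$ modulo $\norm\zeta_H^2$. Therefore, for every flat source in $C^\infty([0,T];V^*)$,
the regularized equation \eqref{weak} has a unique flat solution in $C^\infty([0,T];V)$,
which depends continuously on the source. This is the standard Galerkin argument: one
differentiates $j$ times in $t$, tests with $\pa_t^{j+1}\zeta$, and integrates by parts in
$t$ the source and the terms in which the form has been differentiated.

Let $\zeta$ be the solution with source $F$. Given spatial fields $Z_1,\dots,Z_n$, let
$\varphi_h$ be the composition of their flows at times $h_1,\dots,h_n$. By \eqref{conj} and a
change of variables, $\varphi_h^*\zeta$ solves a problem of the same type. Its coefficients
and source, along with their time derivatives, are smooth functions of $h$ with values in
$L^\infty$. Applying the preceding paragraph to difference quotients in $h$, we see that
$h\mapsto\varphi_h^*\zeta$ is smooth with values in $C^\infty([0,T];V)$. Differentiation at
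$h=0$ yields
\begin{equation}\label{reg}
\cL_{Z_1}\cdots\cL_{Z_n}\zeta\in C^\infty([0,T];V).
\end{equation}
By \eqref{comm} and \eqref{sym}, all $Z^IW$ and $Z^I\mathbb DW$ then belong to
$C^\infty([0,T];H)$.

\subsection{Estimates independent of $\ep$}
For a spatial $Z$ we have $Z^*=-Z+{}$(a smooth function), and integration by parts along $Z$
produces no boundary term. Define
\[
X=\operatorname{diag}\bigl(Z,\cL_Z,-(Z+M_Z)^*\bigr),\qquad
\widetilde X=\operatorname{diag}\bigl(Z,-\cL_Z^*,Z+M_Z\bigr),
\]
and let $X=\widetilde X=\pa_t$ when $Z=\pa_t$. Both operators equal $Z$ plus a smooth matrix.
The identity \eqref{comm} and its adjoint show that $\widetilde X\mathbb D-\mathbb DX$ is a
first order operator in the fields $Z$. Together with \eqref{reg}, they also show that $X^IW$
lies in the domain of $\mathbb D$. By induction, $\widetilde X^I\mathbb D-\mathbb DX^I$ has
order at most $|I|$ in the fields $Z$. Its coefficients are independent of $\eta$ and bounded
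uniformly in $\ep$.

Let $e_N(t)=\sum_{|I|\le N}\norm{Z^IW(t)}_H$. Let $R_j$ be one plus the sum of the norms
$|\cdot|_j$ of $\nabla\eta$, of $\mathbb A$, and of the coefficients in the term $O(W)$ of
\eqref{sym}. For $|I|\le N$, we apply $\widetilde X^I$ to \eqref{sym} and find
\[
\norm{(\mathbb A\pa_t+\mathbb D)X^IW}_H\les|F|_N+\sum_{j\le N}R_{N+1-j}\,e_j .
\]
We pair the equation with $X^IW$, sum over $I$, and use Gronwall's inequality. Since $W$ is
flat and $R_1\les1$, this gives
\[
\sup_te_N\les|F|_N+\sum_{j<N}R_{N+1-j}\sup_te_j .
\]
By interpolation, $R_{N+1-j}R_{j+1}\les R_{N+1}$ and
$R_{N+1-j}|f|_j\les|f|_N+R_{N+1}|f|_0$. Induction on $N$ now yields
\begin{equation}\label{eN}
\sup_te_N\les|f|_N+R_{N+1}|f|_0\le\ccP_N,
\end{equation}
uniformly in $\ep$.

\subsection{Finalizing the proof of Proposition~\ref{Penergy}}
We pass to a weak limit as $\ep\to0$. The limit $\zeta$ is flat, solves \eqref{weak}, and
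obeys \eqref{eN}. Apply the Sobolev inequality on the dyadic layers $d\sim2^{-n}$, in the
variables $(y^1,y^2,\log d)$, and also in the interior. We find that $\zeta$ is smooth in
$[0,T]\times\Om$ and
\begin{equation}\label{point}
|d^{(\al+1)/2}\zeta|_N+|d^{(\al+1)/2}\cD\zeta|_N\le\ccP_N .
\end{equation}
This proves the first part of \eqref{weighted}.

By \eqref{point} and the definition of $\cD_1$, we have
$|\pa_3(d^\al\zeta\cdot\nabla d)|\les d^{\al/2-1}$, so $d^\al\zeta\cdot\nabla d$ has a limit
on $\Ga$. The identity
\[
\int_\Om\dive(\phi\,d^\al\zeta)\,dy=0,\qquad\phi\in C^\infty(\overline\Om),
\]
holds for $\zeta$ smooth on $\overline\Om$. Its left side is a bounded linear function of
$(\zeta,\cD_1\zeta)\in H\times H$, because $d^{-1/2}\in H$. So it holds for our solution too,
and the limit on $\Ga$ is zero. The first line of \eqref{triang} then gives
$d^{\al+1}\theta\to0$. Since
\begin{equation}\label{dq}
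\delta q=-(\ga p+|B|^2)\,\theta+d^{\al+1}\cZ^1\xi
\end{equation}
by \eqref{var}, we conclude that $\delta q\to0$. \qed

\section{Estimates for the divergence and the curl}\label{sec4}

We now show that the solution $\xi$ of Proposition~\ref{Penergy} is smooth up to the
boundary. We work in collar coordinates, and coefficients are again smooth in $y$. Note that
those in \eqref{dq} are smooth in $y$.

\subsection{The divergence}
Since $d\,\theta=\cZ^1\xi$ and $b$ is tangent to $\Ga$, we have
$\delta B=d^{(\al+\kappa)/2-1}\cZ^1\xi$. Hence $B\cdot D\,\delta B=d^\al\cZ^2\xi$. We contract
\eqref{lin} with $\pa_3\eta$ and use \eqref{null} to obtain
\[
\pa_3\delta q=d^\al(\cZ^2\xi+\cZ^0f).
\]
As $\delta q$ vanishes on $\Ga$, integration gives
$\delta q=d^{\al+1}\cH(\cZ^2\xi+\cZ^0f)$, where
\[
\cH u(t,y)=\int_0^1s^\al u(t,y^1,y^2,sy^3)\,ds .
\]
The integral converges by \eqref{weighted}. The function $d^{-\al-1}(\ga p+|B|^2)$ is a
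positive coefficient, so \eqref{dq} implies
\begin{equation}\label{div}
\theta=\cZ^1\xi+\cZ^0\cH(\cZ^2\xi+\cZ^0f).
\end{equation}

\subsection{The curl}
We linearize the Cauchy invariance \eqref{cauchy}, recalling that the variation of $J$ is
$J\theta$. The result is
\begin{equation}\label{lincauchy}
\pa_a\eta\cdot\pa_t^2\pa_3\xi-\pa_a\bigl(\pa_t^2\eta-\Phi(\eta)\bigr)\cdot\pa_3\xi
=\cZ^3\xi+\cZ^2\theta+\cZ^0\nabla f .
\end{equation}
Expand $\pa_3\xi=h^a\pa_a\eta+h^3\pa_3\eta$. Then
\begin{equation}\label{h3}
h^3=Dd\cdot\pa_3\xi=\theta+\cZ^1\xi,
\end{equation}
and \eqref{lincauchy} becomes a system for $h=(h^1,h^2)$,
\begin{equation}\label{ode}
(\pa_a\eta\cdot\pa_{a'}\eta)\,\pa_t^2h^{a'}+\cZ^0\pa_th+\cZ^0h
=\cZ^3\xi+\cZ^2\theta+\cZ^0\nabla f .
\end{equation}
For each $y$, this is a linear ordinary differential equation in $t$, with an invertible
leading matrix and zero initial data. By \eqref{interp}, \eqref{moser}, and Gronwall's
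inequality, its fundamental matrix and the inverse of that matrix satisfy
\begin{equation}\label{mult}
\norm c_N\le C_N(1+\norm\eta_{N+r})\quad\text{for all }N,
\end{equation}
as does every coefficient $c$.

The operator $\cH$ commutes with $\pa_t$, $\pa_a$, and $y^3\pa_3$. Combining \eqref{div},
\eqref{h3}, and Duhamel's formula for \eqref{ode}, we arrive at
\begin{equation}\label{key}
\pa_3\xi=\cT\bigl((Z^I\xi)_{|I|\le4},\ (\pa_{t,y}^jf)_{j\le2}\bigr).
\end{equation}
Here $\cT$ is a finite sum of compositions of three kinds of linear operators:
multiplication by a function satisfying \eqref{mult}, the average $\cH$, and integration in
time from $0$ to $t$.

\subsection{Normal derivatives}

\begin{proposition}\label{Pinverse}
The map $L_\eta\colon\cF_0\to\cF_0$ is bijective, and $(\eta,f)\mapsto L_\eta^{-1}f$ is tame.
\end{proposition}

\begin{proof}
Let $0\le\mu<\al+1$. The operator $\cH$ and integration in time are bounded in the norms
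$|d^\mu\cdot|_N$, and multiplications are handled by \eqref{moser}. Thus, by \eqref{key}, if
$|d^\mu\xi|_N\le\ccP_N$ for all $N$, then $|d^\mu\pa_3\xi|_N\le\ccP_N$ on the collar, with a
larger $r$. Integrating in $y^3$ from $d_0$, we obtain the bound on $\xi$ with $\mu$ replaced
by $\max(\mu-1/2,0)$. We start from \eqref{weighted}, and after finitely many steps
\begin{equation}\label{bounded}
|\xi|_N\le\ccP_N\quad\text{for all }N .
\end{equation}

For each $j$, the fields $Z$ and the operator $\cT$ preserve the class of functions $u$ with
$|\nabla^iu|_N<\infty$ for all $N$ and all $i\le j$. By \eqref{key}, \eqref{bounded}, and
induction on $j$, the function $\xi$ belongs to all these classes. Hence $\xi\in\cF_0$.

Now let $N$ be a multiple of $5$. The operator $\cH$ and integration in time are bounded in
$\norm\cdot_N$ as well. From \eqref{key}, \eqref{moser}, and \eqref{bounded} we get
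$\norm{\nabla\xi}_N\les\norm\xi_{N+4}+\ccP_N$. Therefore
\[
\norm\xi_{N+5}\les|\xi|_{N+5}+\norm{\nabla\xi}_N\les\norm\xi_{N+4}+\ccP_N .
\]
By \eqref{interp} and Young's inequality, $\norm\xi_{N+4}$ is absorbed on the left at the cost
of a multiple of $\norm\xi_0$. We conclude that $\norm\xi_N\le\ccP_N$ for all $N$.

Injectivity is contained in Proposition~\ref{Penergy}. Continuity of the inverse in
$(\eta,f)$ follows from the bound just proved and the identity
$L_{\eta'}^{-1}-L_\eta^{-1}=L_{\eta'}^{-1}(L_\eta-L_{\eta'})L_\eta^{-1}$.
\end{proof}

\section{Growth estimates}\label{sec5}

In this section $K$ and $k$ are as in Theorem~\ref{T2}, and $(\eta_0,\eta_1)\in\cU_K$. We
take $K_0$ so large that the identities of Lemma~\ref{Llin}, and their time derivatives, are
valid for maps with $\norm\eta_k<\infty$. The symbol $O(\cdot)$ now denotes a bound, as usual.

\subsection{Displacements with negative energy}

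\begin{lemma}\label{Lneg}
Let $Q$ be the form associated with $\eta_0$. There are $c_0>0$ and, for large $\la$, fields
$\xi_\la\in C_c^\infty(\Om)$ such that
\[
\norm{\xi_\la}_{C^K}\les\la^K,\qquad
\norm{\xi_\la}_H\gtrsim\la^{-(\al+3)/2},\qquad
Q(\xi_\la)\le-4c_0^2\la\norm{\xi_\la}_H^2 .
\]
\end{lemma}

\begin{proof}
Choose $y_0\in\Ga$ with $\cN_0:=\cN[\eta_0](y_0)<0$. Since $\al(\ga-1)\ge1$, we must have
$\kappa=1$ and $b(y_0)\ne0$. At $y_0$, the vectors $b\cdot\nabla\eta_0$ and $Dd$ are
orthogonal, because their inner product is $b\cdot\nabla d$. We take them as the directions
of the first and third axes of the target space. For a nonzero field
$\phi\in C_c^\infty(\{x_3>0\})$, put
\[
\xi_\la(y)=\phi\bigl(\la\nabla\eta_0(y_0)(y-y_0)\bigr).
\]
Then $\la^{\al+3}\norm{\xi_\la}_H^2$ has a positive limit as $\la\to\infty$.

Let $p_0$, $q_0$, and $B_0^2$ be the values at $y_0$ of $p$, $q$, and $|B|^2$, each divided by
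$d^{\al+1}$. Write $\theta=\dive_x\phi$. By \eqref{Qplus} and the second expression in
\eqref{Qone}, $\la^{\al+2}Q(\xi_\la)$ converges to a positive multiple of
\[
\int x_3^{\al+1}\Bigl(\ga p_0\theta^2+B_0^2|\pa_1\phi-\theta e_1|^2
+q_0(\pa_i\phi^j\pa_j\phi^i-\theta^2)\Bigr)dx .
\]
With $\nu=\al-\cN_0$, the computation that led to \eqref{square} turns this integral into
\begin{equation}\label{model}
\begin{split}
&\int x_3^{\al+1}\Bigl(\ga p_0\Bigl(\theta+\frac{\nu\phi^3}{x_3}\Bigr)^2
+B_0^2|\pa_1\phi-\theta e_1|^2\Bigr)dx\\
&\qquad+(\al+1)q_0\,\cN_0\int x_3^{\al-1}(\phi^3)^2\,dx .
\end{split}
\end{equation}
Fix a nonzero $\psi_0\in C_c^\infty(\{x_3>0\})$, let $\psi(x)=\psi_0(\ep x_1,x_2,x_3)$, and
choose
\[
\phi=\bigl(-\nu x_3^{-1}\pa_2\psi,\ -\pa_1\pa_3\psi,\ \pa_1\pa_2\psi\bigr).
\]
Then $\theta=\pa_1\phi^1=-\nu\phi^3/x_3$, and
$\pa_1\phi-\theta e_1=(0,\pa_1\phi^2,\pa_1\phi^3)$. The first line of \eqref{model} is thus
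$O(\ep^3)$, while the second is a negative multiple of $\ep$. We fix $\ep$ small, and the
lemma follows.
\end{proof}

\subsection{Separation of nearby solutions}
For an integer $M\ge1$, let $\cS_M$ be the set of data in $\cU_K$ that have a solution on
$[0,1/M]$ with $\norm\eta_k\le M$ and $J\ge1/M$.

\begin{proposition}\label{Pgrowth}
If $(\eta_0,\eta_1)\in\cS_M$ and $\la$ is large, then
\begin{equation}\label{pert}
(\eta_0,\eta_1)+\la^{-K-1}\bigl(\xi_\la,\ c_0\la^{1/2}\xi_\la\bigr)\notin\cS_M .
\end{equation}
\end{proposition}

\begin{proof}
Suppose the contrary, and let $\eta$ and $\eta+\xi$ be solutions for the two data, with the
bounds defining $\cS_M$. We work on $[0,t_\la]$, where $t_\la=\la^{-9/20}$. All constants are
independent of $\la$, and $\nabla\xi$ is uniformly small on this interval. Set
\[
I(t)=\norm\xi_H^2,\qquad
Y(t)=\norm\xi_H\Bigl(\norm\xi_H+\sum_Z\norm{Z\xi}_H\Bigr),
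\]
where the sum is over the spatial fields.

We first bound the nonlinear terms. With $j=\lfloor k/5\rfloor$, Taylor expansion at a small
scale $s$ gives
\[
\norm{\xi(t)}_{C^2}\les s^{-2-(\al+3)/2}\norm\xi_H+s^{j-2}M .
\]
For $K_0$ large, optimizing in $s$ yields $\norm{\xi(t)}_{C^2}^2\les\norm\xi_H$. Since
$\Phi(\eta+\xi)=\Phi(\eta)=0$, it follows that
\begin{equation}\label{rem}
\norm{L_\eta\xi}_H\les\norm{\xi(t)}_{C^2}^2\les\norm\xi_H .
\end{equation}

Next we derive an energy inequality. Write $\xi=\nabla\eta\,\zeta$ and set
\[
\dot\xi=\nabla\eta\,\pa_t\zeta=\pa_t\xi+O(|\xi|),\qquad
E=\norm{\dot\xi}_H^2+Q(\xi).
\]
By \eqref{rem},
\[
\frac d{dt}\norm{\dot\xi}_H^2=-2Q(\xi,\dot\xi)+O\bigl(I+\norm{\dot\xi}_H^2\bigr).
\]
Also, $\frac d{dt}Q(\xi)=2Q(\xi,\dot\xi)+\dot Q_++\dot Q_1$, where $\dot Q_+$ and $\dot Q_1$
are the time derivatives of $Q_+$ and $Q_1$ at fixed $\zeta$. By \eqref{pull}, the derivatives
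of $\theta$ and $\delta B$ at fixed $\zeta$ are $O(|\xi|)$ and $O(|\delta B|+|B_*||\xi|)$.
Hence $|\dot Q_+|\les Q_++I$. By \eqref{null} and \eqref{Qone}, $|Q_1|+|\dot Q_1|\les Y$.
Since $\norm{\dot\xi}_H^2+Q_+=E-Q_1$, we obtain
\begin{equation}\label{Eprime}
E'\le C_1E+C_2Y .
\end{equation}
By Lemma~\ref{Lneg}, $E(0)\le\bigl((c_0\la^{1/2}+C)^2-4c_0^2\la\bigr)I(0)\le0$.

We now follow the growth rate $w=I'/(2I)$, for which $w(0)=c_0\la^{1/2}$. Let $[0,t_1]$ be the
largest initial subinterval of $[0,t_\la]$ on which $w\ge w(0)/2$. On it,
\begin{equation}\label{grow}
I'\ge c_0\la^{1/2}I,\qquad
\norm\xi_H\ge\norm{\xi(0)}_H\gtrsim\la^{-K-1-(\al+3)/2}.
\end{equation}
Integration by parts along the spatial fields $Z$ gives the interpolation inequality
\[
\norm{Z\xi}_H\les\norm\xi_H^{1-1/k}\Bigl(\sum_{|I'|\le k}\norm{Z^{I'}\xi}_H\Bigr)^{1/k}
\les\norm\xi_H^{1-1/k}.
\]
Since $k\ge3K/4$, we have $K+1+(\al+3)/2\le7k/5$ for $K_0$ large. Thus $Y\les\la^{7/5}I$ on
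$[0,t_1]$. From \eqref{Eprime}, $E(0)\le0$, and \eqref{grow}, we get
\begin{equation}\label{Ebound}
E(t)\le C\la^{7/5}\int_0^tI\le C\la^{9/10}I(t).
\end{equation}

On the other hand, \eqref{rem} implies
\[
\tfrac12I''=\norm{\pa_t\xi}_H^2-Q(\xi)+O(I)
=\norm{\pa_t\xi}_H^2+\norm{\dot\xi}_H^2-E+O(I).
\]
By the Cauchy--Schwarz inequality, $\norm{\pa_t\xi}_H^2\ge w^2I$ and
$\norm{\dot\xi}_H^2\ge(w-C)^2I$. With \eqref{Ebound}, this gives
\[
w'=\frac{I''}{2I}-2w^2\ge-Cw-C\la^{9/10}\quad\text{on }[0,t_1].
\]
Hence $w(t_1)\ge e^{-Ct_\la}c_0\la^{1/2}-C\la^{9/20}>w(0)/2$ for large $\la$, and so
$t_1=t_\la$. By \eqref{grow},
\[
I(t_\la)\gtrsim\la^{-2K-\al-5}\exp\bigl(c_0\la^{1/20}\bigr).
\]
This is impossible for large $\la$, because $I\les M^2$.
\end{proof}

\section{Conclusion}\label{sec6}

It remains to deduce the main results from Propositions~\ref{Pinverse} and~\ref{Pgrowth}.

\subsection{Existence and uniqueness}
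Let $\eta^\circ$ be admissible, and consider the smooth tame map
\[
(\eta^*,\xi)\mapsto\bigl(\eta^*,\ \Phi(\eta^*+\xi)-\Phi(\eta^*)\bigr)
\]
from a neighborhood of $(\eta^\circ,0)$ in $\cF\times\cF_0$ to $\cF\times\cF_0$. Its derivative
is triangular, with the identity and $L_{\eta^*+\xi}$ on the diagonal. By Lemma~\ref{Ltame},
Proposition~\ref{Pinverse}, and Theorem~\ref{TNM}, it has a smooth tame local inverse. So
there are $r_0$ and a smooth map $\Xi$ with values in $\cF_0$, defined when
$\norm{\eta^*-\eta^\circ}_{r_0}+\norm f_{r_0}$ is small, such that $\Xi(\eta^\circ,0)=0$ and
\begin{gather}
\Phi\bigl(\eta^*+\Xi(\eta^*,f)\bigr)=\Phi(\eta^*)+f,\label{Xi}\\
\norm{\Xi(\eta^*,f)}_N\le C_N\bigl(1+\norm{\eta^*}_{N+r_0}+\norm f_{N+r_0}\bigr).
\label{Xitame}
\end{gather}
We shrink the domain of $\Xi$ so that $\eta^*+\Xi(\eta^*,f)$ is always admissible.

The equation \eqref{lag1} expresses $\pa_t^j\eta(0)$ as a smooth function of $y$ and of the
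derivatives of the datum of order at most $j$. By Borel's lemma, there is a smooth map
$\eta^\circ$ with these time derivatives at $t=0$. Then $\Phi(\eta^\circ)$ is flat, and
$\eta^\circ$ is admissible on a short interval. Let $\chi\in C_c^\infty(\RR)$ equal $1$ on
$[0,1]$. As $\ep\to0$, the function $f=-\chi(t/\ep)\Phi(\eta^\circ)$ tends to zero in $\cF_0$.
By \eqref{Xi}, for small $\ep$ the map $\eta^\circ+\Xi(\eta^\circ,f)$ solves \eqref{lag} on
$[0,\ep]$. From now on $T$ is this $\ep$, the symbol $\eta^\circ$ denotes the solution just
found, and $\Xi$ is the map associated with it on $[0,T]$.

Let $\eta$ be another smooth solution with the same datum. Then $\eta-\eta^\circ$ is flat, so
$\xi_\ep=\chi(t/\ep)(\eta-\eta^\circ)$ tends to zero in $\cF_0$. The function
$f_\ep=\Phi(\eta^\circ+\xi_\ep)$ vanishes for $t\le\ep$. For small $\ep$, local injectivity
gives
\[
\xi_\ep=\Xi(\eta^\circ,f_\ep)
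=\int_0^1L^{-1}_{\eta^\circ+\Xi(\eta^\circ,sf_\ep)}f_\ep\,ds .
\]
By the last assertion of Proposition~\ref{Penergy}, the integrand vanishes for $t\le\ep$.
Thus $\eta=\eta^\circ$ near $t=0$. The argument can be restarted at any $t_0<T$ up to which
the two solutions agree, and therefore they agree on $[0,T]$. This proves
Theorem~\ref{T1}(i). It also proves uniqueness for every admissible smooth solution.

\subsection{Dependence on the data}
Let $r=\max(r_0+5,15)$ and $K\ge2r$. Consider a smooth datum within distance $\ep$ of
$(\eta_0,\eta_1)$ in $C^K\times C^K$. For $j<K$, its formal derivative $\pa_t^j\eta(0)$ differs
from $\pa_t^j\eta^\circ(0)$ by $O(\ep)$ in $C^{K-j}$. We extend these differences to $\RR^3$
and apply the standard right inverse of the trace map on $H^K(\RR^4)$. Both operations preserve
smoothness. We obtain $\eta^*\in\cF$ with the prescribed derivatives for $j<K$, and with
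$\eta^*-\eta^\circ=O(\ep)$ in $H^K\subset C^{K-3}$. The derivatives of order $j\ge K$ are then
corrected by adding a Borel series $\sum_{j\ge K}\chi(t/\ep_j)t^ja_j(y)$, which can be made
arbitrarily small in $C^{K-1}$. After this correction $\Phi(\eta^*)$ is flat, and
\[
\norm{\eta^*-\eta^\circ}_{C^{K-3}}+\norm{\Phi(\eta^*)}_{C^{K-5}}\le C_K\ep .
\]
For small $\ep$, by \eqref{Xi} and \eqref{Xitame},
\begin{equation}\label{sol}
\eta=\eta^*+\Xi\bigl(\eta^*,-\Phi(\eta^*)\bigr)
\end{equation}
is an admissible smooth solution on $[0,T]$ with the given datum, and
$\norm\eta_{K-r}\le C_K$.

A datum that is only $C^K$ is a limit of smooth data. Since $K-r\ge15$, a subsequence of the
corresponding solutions converges in $C^2$. The limit is a solution satisfying the same
bound. This proves (iii).

If a sequence of smooth data converges to $(\eta_0,\eta_1)$ in $C^\infty$, we let $K$ tend to
infinity slowly along the sequence. Then $\eta^*\to\eta^\circ$ in $C^\infty$. By \eqref{sol}
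and the continuity of $\Xi$, the solutions converge to $\eta^\circ$. Uniqueness shows that they
do not depend on the choice of $\eta^*$. The same reasoning applies at every nearby smooth
datum, since its solution is admissible on $[0,T]$. This proves (ii) and completes the proof
of Theorem~\ref{T1}.

\subsection{Generic nonexistence}
A sequence of solutions that is bounded in $\norm\cdot_k$ has a subsequence converging in
$C^2$, and the bound passes to the limit. Hence $\cS_M$ is closed in $\cU_K$. The perturbation
in \eqref{pert} is $O(\la^{-1/2})$ in $C^K\times C^K$, so $\cS_M$ has empty interior by
Proposition~\ref{Pgrowth}. Every datum in $\cU_K$ that has a solution with
$\norm\eta_k<\infty$ belongs to some $\cS_M$. This proves Theorem~\ref{T2}.

\subsection{Sharpness of the conditions}
We finally prove Corollary~\ref{C1}. Sufficiency is Theorem~\ref{T1}. Suppose that neither
(a) nor (b) holds. We claim that $(\eta_0,\eta_1)$ lies in the closure of $\cU_K$ for every
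$K$. If $\al(\ga-1)=1$, the failure of (b) already means that $\min_\Ga\cN[\eta_0]<0$. If
$\al(\ga-1)>1$, there is $y_0\in\Ga$ with $\cN[\eta_0](y_0)\le0$, and $|B|^2/p>0$ at $y_0$ by
\eqref{newcomb}. We compose $\eta_0$ with a volume-preserving linear map, close to the
identity, that lengthens $b\cdot\nabla\eta_0(y_0)$. By \eqref{qbar}, this makes $\cN$ negative
at $y_0$, and the claim follows.

Every $C^K\times C^K$ neighborhood of the datum therefore contains a nonempty open subset of
$\cU_K$. Given $r$, take $K\ge\max(K_0,4r)$, so that $K-r\ge3K/4$. By Theorem~\ref{T2} and
Baire's theorem, this open set contains a datum that has no solution with
$\norm\eta_{K-r}<\infty$. Thus (iii) fails for every $T$ and $r$, which proves the corollary.

\end{document}
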